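\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[margin=1.08in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NV}{\mathcal{N}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Fr}{\operatorname{Fr}}
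\newcommand{\adj}{\operatorname{adj}}
\newcommand{\aug}{\operatorname{aug}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bX}{\mathbf{X}}

\title[Simultaneous non-vanishing of quadratic twists]{Kato's classes and simultaneous non-vanishing of quadratic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_1,\dots,f_r$ be holomorphic newforms of even weights, with levels
dividing $N$ and arbitrary characters. Suppose that their twists by one
quadratic character, ramified at some prime not dividing $2N$, all have
nonzero central $L$-value. We prove that the same is then true for
infinitely many quadratic characters. There is no restriction on $r$ or on
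the residual Galois representations, and complex multiplication is allowed.
The proof patches Kato's $2$-adic Euler system along auxiliary primes. The
patched class satisfies a square linear system over a power series ring,
and the determinant of this system absorbs the Euler factors, which need
not be units. Hilbert reciprocity and Chebotarev's theorem control the
system modulo $2$.

It follows that every newform of even weight and trivial character has a
quadratic twist whose central value is nonzero over every finite layer of
some infinite multiquadratic extension of $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f_1,\dots,f_r$ be cuspidal newforms of even weights
$k_1,\dots,k_r$, with levels dividing $N$ and arbitrary characters. For a
fundamental discriminant $D$, including $D=1$, let $\chi_D$ be the
corresponding character. We study the set
\[
  \NV=\{D:\ L(f_i\otimes\chi_D,k_i/2)\ne0\text{ for }i=1,\dots,r\}.
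\]
This set can be empty. For instance, the eigenforms of level one and weights
$12$ and $18$ have opposite root numbers after every quadratic twist. We
show that a single element of $\NV$, outside an explicit finite set,
produces infinitely many.

Fix an embedding $\overline\Q\subset\overline\Q_2$, and let $V_i$ be the
$2$-adic Galois representation of $f_i$, with the Tate twist corresponding
to the central point.

\begin{definition*}
A fundamental discriminant $D_0$ is \emph{regular} if some element of
$G_\Q=\Gal(\overline\Q/\Q)$ acts trivially on $\mu_{2^\infty}$ and acts as
$-1$ on each $V_i\otimes\chi_{D_0}$.
\end{definition*}

If $D_0$ has a prime factor not dividing $2N$, then an inertia group at that
prime contains such an element. Hence every $D_0$ not dividing $8N$ is
regular.

\begin{theorem}[Propagation of non-vanishing]\label{thm:main}
If $\NV$ contains a regular discriminant $D_0$, then $\NV$ is infinite. More
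precisely, there are infinitely many pairwise coprime squarefree integers
$m>1$, each a product of a bounded number of primes congruent to $1$ modulo
$8$ and not dividing $ND_0$, such that
\[
  L(f_i\otimes\chi_{D_0m},k_i/2)\ne0\qquad(i=1,\dots,r).
\]
\end{theorem}

\begin{corollary}[Dichotomy]\label{cor:dichotomy}
For every finite family of newforms of even weights and levels dividing
$N$, either $\NV$ is infinite or every element of $\NV$ divides $8N$.
\end{corollary}

The theorem does not produce the first twist. In particular, we do not prove
that root numbers are the only obstruction to $\NV\ne\varnothing$, and we do
not treat the divisors of $8N$ that fail to be regular. For a given family,
the hypothesis can be verified by evaluating $r$ central values.

For $r=1$, non-vanishing of quadratic twists is classical
\cite{Waldspurger,BFH,FH}. The simultaneous problem was raised, already for
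two forms, by Chinta--Friedberg--Hoffstein \cite[Section~2.1]{CFH} and
Hoffstein--Kontorovich \cite[Section~1.4]{HK}. Munshi \cite{Munshi} proved
for two eigenforms of level one that one simultaneous non-vanishing twist
gives infinitely many. The product of the $L$-functions has degree $2r$, so
for large $r$ it is far beyond the present range of moment estimates.

Kriz and Nordentoft \cite{KN} treated arbitrarily many forms by means of
horizontal $p$-adic $L$-functions, and obtained quantitative bounds. They
also start from one simultaneous non-vanishing twist. For quadratic twists
they need, in addition, primes at which all $r$ Euler factors are $2$-adic
units. There are no such primes if, for example, one of the forms has level
one. For elliptic curves over $\Q$, simultaneous non-vanishing follows from
the proof of Goldfeld's conjecture announced by OpenAI
\cite{OpenAIGoldfeld}; see \cite{GoldfeldSim}. The preprint \cite{Eta}
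treats particular newforms related to powers of the eta function.
Theorem~\ref{thm:main} applies in all even weights and all levels, with any
coefficient fields and any residual representations.

Since the number of forms is arbitrary, the theorem can be iterated. This
gives a statement in which no first twist has to be assumed.

\begin{corollary}[Multiquadratic towers]\label{cor:tower}
Let $f$ be a newform of even weight $k$ and trivial character. There are a
fundamental discriminant $D_0$ and an infinite multiquadratic extension
$K_\infty/\Q$ such that
\[
  L(f\otimes\chi_{D_0}\chi,k/2)\ne0
\]
for every continuous character $\chi$ of $\Gal(K_\infty/\Q)$.
\end{corollary}

Here is an outline of the proof of Theorem~\ref{thm:main}. Given $n$ pairs of
auxiliary primes, the twists by products of these pairs are indexed by the
cube $\{0,1\}^n$. Modulo a fixed power of $2$, a family of twisted values
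that comes from an integral group ring is a polynomial of bounded degree on
this cube. For large $n$, such a polynomial repeats its value at the origin.
This proves non-vanishing at another vertex, provided that the value at the
origin has valuation bounded independently of $n$. The difficulty is that
this value contains one Euler factor for each auxiliary prime.

We remove these factors by letting the auxiliary primes tend to $1$ in
$\Z_2$. Kato's classes then converge to a cocycle over a power series ring
$\Lambda$, and their dual exponentials converge to a series $\FF\in\Lambda$.
The relations in the Galois group give a square linear system
\[
  \bM v=\FF e,
\]
where $v$ records the values of the cocycle and $e$ is a standard basis
vector. Let $u$ be the greatest common divisor of the entries of $v$. Then
$\FF$ divides $u\det\bM$, and we treat the two factors separately. One extra
variable separates the Euler factors from each other, and shows that none of
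them contributes to $u$. They all appear in $\det\bM$, where they can be
divided out explicitly if a certain matrix of quadratic residue symbols is
invertible modulo $2$. The primes are taken in pairs to make it so.

Several of these ideas come from earlier work. Congruences over many tame
variables are the basis of \cite{KN}. The comparison of Kato's class with a
determinant on a cube of quadratic twists, followed by a congruence between
two vertices, is used for elliptic curves by OpenAI \cite{OpenAITwo} and
taken up by Burungale--Tian \cite{BT}. Our limit is Taylor--Wiles patching in
the ultrafilter form of Scholze \cite{Scholze}, which Sweeting
\cite{Sweeting} applied to Heegner points. The description of Galois groups
by inertia generators follows Koch \cite{Koch}. The role of residue symbols
between auxiliary primes in twist families is familiar from
Friedlander--Iwaniec--Mazur--Rubin \cite{FIMR} and Smith \cite{Smith}. The
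only deep input to the proof, beyond standard facts on modular Galois
representations, is the work of Kato \cite{Kato}.

Section~\ref{sec:kato} recalls Kato's classes and represents them by
canonical cocycles. Section~\ref{sec:linking} constructs the pairs of primes,
and Section~\ref{sec:patching} derives the linear system.
Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.
Section~\ref{sec:towers} contains the application to towers, and
Section~\ref{sec:example} treats five forms of level one.

\section{Kato's classes as normalized cocycles}\label{sec:kato}

Until the end of Section~\ref{sec:proof}, we replace each $f_i$ by the
newform attached to $f_i\otimes\chi_{D_0}$. Thus
\[
  L(f_i,k_i/2)\ne0\qquad(i=1,\dots,r),
\]
and there is an element $\iota\in G_\Q$ that acts trivially on
$\mu_{2^\infty}$ and as $-1$ on every $V_i$. In this section we state what we
need from the Euler system. We then remove the ambiguity by coboundaries, so
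that the norm relations become identities between cocycles.

\subsection{The Euler system}

Let $\OO$ be the ring of integers of a finite extension of $\Q_2$ over which
all the $V_i$ are defined, and let $\varpi$ be a uniformizer. In the notation
of \cite{Kato}, put $T_i=V_{O_\lambda}(f_i)(k_i/2)\otimes\OO$ and
$V_i=T_i[1/2]$. We fix a basis of $T_i$ and write
$\rho_i:G_\Q\to\mathrm{GL}_2(\OO)$ for the action. The representation $V_i$
is absolutely irreducible \cite[Theorem~2.3]{Ribet} and has distinct
Hodge--Tate weights. We omit the index $i$ when treating one form at a time.

For an odd squarefree integer $m$, let $\Delta_m=\prod_{q\mid m}\Delta_q$ be
the maximal $2$-group quotient of $\Gal(\Q(\mu_m)/\Q)$. Put
$R_m=\OO[\Delta_m]$, and let $\Psi_m:G_\Q\to R_m^\times$ be the tautological
character. We let $G_\Q$ act on $T\otimes R_m$ by $\rho\Psi_m$. Fix a
decomposition group $G_{\Q_2}\subset G_\Q$. The dual exponential has
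one-dimensional target, and we regard it as a linear form $\exp^*$ on
$H^1(G_{\Q_2},V)$.

\begin{proposition}[Kato]\label{prop:kato}
There are a finite set $\Sigma_0$, containing $2$ and the primes dividing the
levels, and, for every form in the family and every squarefree $m$ prime to
$\Sigma_0$, a class $z_m\in H^1(G_\Q,T\otimes R_m)$, unramified outside
$\Sigma_0$ and $m$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $q\notin\Sigma_0$ is a prime not dividing $m$, then the projection
$R_{mq}\to R_m$ sends $z_{mq}$ to
\[
  \det\bigl(1-q^{-1}\rho(\Fr_q)\Psi_m(\Fr_q)\bigr)\,z_m,
\]
where $\Fr_q$ is an arithmetic Frobenius element.
\item We have $\exp^*(z_1)\ne0$. If $m'\mid m$, $m'\equiv1\pmod8$, and
$\exp^*(\chi_{m'}(z_m))\ne0$, then $L(f\otimes\chi_{m'},k/2)\ne0$.
\item For every finite set $\Sigma\supseteq\Sigma_0$, the space
$H^1(G_{\Q,\Sigma},V)$ is spanned by $z_1$.
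\end{enumerate}
\end{proposition}

\begin{proof}
Take the integral classes ${}_{c,d}z_m^{(2)}(f,k/2,k-1,a(A),S)$ of
\cite[(8.1.3)]{Kato}, with $c,d,a,A$ fixed and $S$ the set of primes dividing
$2mAN$, where $N$ is the level. Include the primes dividing $cdA$ in
$\Sigma_0$. Apply Shapiro's lemma and project to $R_m$. Part~(a) is
\cite[Proposition~8.12]{Kato}.

By \cite[Theorems~6.6 and~9.7]{Kato}, the dual exponential of $\chi(z_m)$ is
a multiple of the central value of $\bar f\otimes\chi$ with the Euler factors
at $S$ removed. For real $\chi$, this value vanishes exactly when
$L(f\otimes\chi,k/2)$ does. For (b) it remains to choose the parameters so
that the multiplier is nonzero for $\chi=1$. Average the multiplier over $a$
against a primitive character modulo $A$ of the required parity. By
\cite[Theorem~6.6]{Kato}, the result is a nonzero constant times
\[
  (c^2-\zeta c^{u})(d^2-\zeta'd^{v})
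\]
times the corresponding twisted $L$-value at $k-1$. Here $u,v$ are integers,
and $\zeta,\zeta'$ are the values at $c,d$ of Dirichlet characters that are
nontrivial for large $A$. We choose $c,d>0$ with $\zeta,\zeta'\ne1$. The
twisted value is nonzero by absolute convergence if $k\ge4$, and for a
suitable character by \cite{Rohrlich} if $k=2$. Hence some $a$ has a nonzero
multiplier.

Finally, $H^1(\Z[1/2],V)$ has dimension one by \cite[Theorem~14.5]{Kato},
because $L(f,k/2)\ne0$. This gives (c), since $H^1(\Q_p,V)=0$ for odd $p$.
\end{proof}

The continuous cocycles on $G_{\Q_2}$ with values in $V$ form a
finite-dimensional space, so every linear form on it is a finite combination
of evaluations. We may therefore fix $h_a\in G_{\Q_2}$ and
$\xi_a\in\operatorname{Hom}_\OO(T,\OO)$ such that
\begin{equation}\label{eq:functional}
  \EE(z)=\sum_a\xi_a\bigl(z(h_a)\bigr)
\end{equation}
is a fixed nonzero multiple of $\exp^*(z)$. We use the same formula for
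cocycles with values in $T\otimes R$, for any $\OO$-algebra $R$.

\subsection{Normalization}

Let $F$ be the field cut out by $\mu_4$ and all the modules $T_i/\varpi$, and
put $\Gamma=\Gal(F/\Q)$. Then $F$ is unramified outside $\Sigma_0$, the
groups $\rho_i(G_F)$ are pro-$2$, and $\iota\in G_F$. Let $G'$ be the
absolute Galois group of $F\Q^{\mathrm{ab}}$.

\begin{lemma}[An element of infinite order]\label{lem:delta}
There is $\delta\in G'$ such that, for every $i$, we have
$\rho_i(\delta)\equiv1\pmod4$ and the eigenvalues $\alpha_i^{\pm1}$ of
$\rho_i(\delta)$ are not roots of unity.
\end{lemma}

\begin{proof}
The Lie algebra $\mathfrak h_i$ of $\rho_i(G')$ consists of matrices of trace
zero and is normalized by $\rho_i(G_\Q)$. Suppose that all its elements are
nilpotent. By Engel's theorem their common kernel is nonzero. It is Galois
stable, so $\mathfrak h_i=0$ and $\rho_i(G')$ is finite. Since
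$[G_\Q,G_F]\subseteq G'$, the group $G_\Q$ then acts trivially on the Lie
algebra of $\rho_i(G_F)$. By Schur's lemma an open subgroup of $G_\Q$ acts by
scalars, which is impossible because the Hodge--Tate weights are distinct.

Thus the determinant of the $i$-th component is a nonzero polynomial function
on the Lie algebra of the image of $G'$ in $\prod_i\mathrm{GL}(V_i)$. Choose
an element $Y$ at which none of these $r$ functions vanishes, and take
$\delta$ with image $\exp(2^aY)$ for large $a$.
\end{proof}

Call a cocycle $z$ \emph{normalized} if $z(\delta)=0$. The element $\delta$
acts on $T\otimes R_m$ by $\rho(\delta)$, and $\rho(\delta)-1$ is injective.
Hence a class has at most one normalized representative, and it has one after
multiplication by the nonzero constant $\det(\rho(\delta)-1)$. We multiply
the Euler system by this constant, and from now on $z_m$ denotes the
normalized cocycle. By uniqueness, Proposition~\ref{prop:kato}(a) is an
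identity of cocycles.

\section{Auxiliary primes and linking modulo \texorpdfstring{$2$}{2}}\label{sec:linking}

The linear system of Section~\ref{sec:patching} will be governed modulo
$\varpi$ by quadratic residue symbols in $F$. The symbols between different
rational primes can be prescribed by Chebotarev's theorem. Those between
conjugates of one prime are spins in the sense of \cite{FIMR}, and we make no
attempt to prescribe them. Instead we pair two primes with the same spins.

\subsection{Admissible primes}

For a finite set $\Sigma\supseteq\Sigma_0$, let $F_\Sigma$ be the maximal
abelian extension of $F$ of exponent $2$ unramified outside $\Sigma$. It is
finite and Galois over $\Q$.

Choose a prime $\ell\notin\Sigma_0$ and a place above it whose Frobenius
agrees with $\iota$ on $F_{\Sigma_0}$. Then $\ell$ splits completely in $F$.
Let $\fl$ be the chosen prime of $F$, and put
\[
  \Sigma=\Sigma_0\cup\{\ell\}.
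\]
The Artin symbol of $\ell\in F_\fl^\times$ agrees with $\iota$ on
$F_{\Sigma_0}$, and $\Gal(F_\Sigma/F_{\Sigma_0})$ is generated by inertia
groups above $\ell$. These inertia groups act trivially on the $V_i$ and on
$\mu_{2^\infty}$. After multiplying $\iota$ by suitable inertia elements, we
may therefore assume that
\begin{equation}\label{eq:iota}
  \iota|_{F_\Sigma}\text{ is the Artin symbol of }\ell\in F_\fl^\times.
\end{equation}
As $-1$ is a square in $F$, the Hilbert symbol
$(\ell,\ell)_\fl=(\ell,-1)_\fl$ is trivial. In particular, $\iota$ fixes
$\sqrt\ell$.

Every auxiliary prime $q\notin\Sigma$ will come with a chosen place of
$\overline\Q$ above it. We write $\fq$ for the induced prime of $F$, and
$\phi_q$ for a lift of Frobenius to the decomposition group whose image in
$\Delta_q$ is trivial.

\begin{definition*}
An auxiliary prime $q$ is \emph{admissible} if $\phi_q$ agrees with $\iota$
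on $F_\Sigma$.
\end{definition*}

An admissible prime splits completely in $F$, and so is congruent to $1$
modulo $4$.

\begin{lemma}[Kummer generators]\label{lem:pi}
If $q$ is admissible, there is $\pi_q\in F^\times$ that has odd valuation at
$\fq$, has even valuation at every other prime not above $\Sigma$, lies in
$\ell F_\fl^{\times2}$, and is a square at every other prime above $\Sigma$.
Its norm to $\Q$ lies in $q\ell\,\Q^{\times2}$.
\end{lemma}

\begin{proof}
By class field theory, $\Gal(F_\Sigma/F)$ is the quotient of the id\`ele
group by $F^\times$, the squares, and the local units away from $\Sigma$. By
\eqref{eq:iota}, a uniformizer at $\fq$ and the element
$\ell\in F_\fl^\times$ have the same image in this quotient. This gives
$\pi_q$. Its norm has odd valuation exactly at $q$ and $\ell$, and is
positive because $F$ is totally imaginary.
\end{proof}

\subsection{Linking elements}

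Fix a square root $s_\gamma$ of $\gamma\pi_q$ for each $\gamma\in\Gamma$. For
$g\in G_\Q$, write $g(s_{g^{-1}\gamma})=(-1)^{c_\gamma(g)}s_\gamma$, and put
\[
  \kappa_q(g)=\sum_{\gamma\in\Gamma}c_\gamma(g)\gamma\in\F_2[\Gamma].
\]
Then $\kappa_q(gh)=\kappa_q(g)+g\kappa_q(h)$, so $\kappa_q$ is a cocycle. For
admissible primes $q$ and $q'$, possibly equal, define the \emph{linking
element}
\[
  \lambda(q,q')=\kappa_{q'}(\phi_q)\in\F_2[\Gamma].
\]
Let $\aug$ be the augmentation of $\F_2[\Gamma]$, and let $*$ be the
anti-involution induced by $\gamma\mapsto\gamma^{-1}$.

\begin{lemma}[Reciprocity]\label{lem:reciprocity}
For admissible $q$ and $q'$, we have $\lambda(q',q)=\lambda(q,q')^*$.
Moreover, $\aug\lambda(q,q')=0$ if and only if $\phi_q$ fixes $\sqrt{q'}$. In
particular, $\aug\lambda(q,q)=0$.
\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma$, and assume that $\gamma\ne1$ if $q=q'$. We apply
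Hilbert reciprocity to $(\gamma\pi_{q'},\pi_q)$. At a prime above $\Sigma$
one of the two entries is a square, unless the prime is $\fl$ and $\gamma=1$.
In that case the symbol is $(\ell,\ell)_\fl=1$. There are no real places, so
only $\fq$ and $\gamma\fq'$ contribute. Their contributions are given by the
coefficient of $\gamma$ in $\lambda(q,q')$ and the coefficient of
$\gamma^{-1}$ in $\lambda(q',q)$. Hence these coefficients agree. In the
excluded case there is nothing to prove.

The augmentation of $\lambda(q,q')$ records the action of $\phi_q$ on a
square root of the norm of $\pi_{q'}$, hence on $\sqrt{q'\ell}$. Since $q$ is
admissible, $\phi_q$ fixes $\sqrt\ell$. It fixes $\sqrt q$ because its image
in $\Delta_q$ is trivial.
\end{proof}

\begin{proposition}[Isolated invertible pairs]\label{prop:pairs}
Let $L\supseteq F_\Sigma$ be a finite Galois extension of $\Q$, let $n\ge1$,
and put $J=n(2^{|\Gamma|}+1)$. Let $\phi^{(1)},\dots,\phi^{(J)}\in G_\Q$ agree
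with $\iota$ on $F_\Sigma$. There are distinct admissible primes
$q_1,\dots,q_{2n}$, unramified in $L$, and distinct indices
$s_1,\dots,s_{2n}\le J$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The element $\phi_{q_j}$ agrees with $\phi^{(s_j)}$ on $L$.
\item The element $\phi_{q_j}$ fixes $\sqrt{q_{j'}}$ for all $j,j'$.
\item The matrix $1+\bigl(\lambda(q_j,q_{j'})\bigr)_{j,j'}$ is block diagonal,
with $n$ invertible blocks in $M_2(\F_2[\Gamma])$ corresponding to the pairs
$(q_{2a-1},q_{2a})$.
\end{enumerate}
\end{proposition}

\begin{proof}
For an admissible $q$, put $a_q=1+\lambda(q,q)$. Exactly one element of the
form $a_q^t$, with $t\ge1$, is idempotent; put $e_q=1+a_q^t$. By
Lemma~\ref{lem:reciprocity}, $e_q^*=e_q$ and $\aug e_q=0$. Modulo a maximal
ideal of the commutative ring $\F_2[a_q]$, exactly one of $a_q$ and $e_q$
vanishes. Thus $a_q^2+e_q^2$ is a unit, and
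\begin{equation}\label{eq:block}
  \begin{pmatrix}a_q&e_q\\e_q&a_q\end{pmatrix}
\end{equation}
is invertible.

Suppose that finitely many admissible primes $q$, unramified in $L$, have
been chosen. Their valuations show that the elements $\gamma\pi_q$ are
independent modulo squares in $L$. By Chebotarev's theorem, we can choose a
new prime $q'$ such that $\phi_{q'}$ agrees on $L$ with any given
$\phi^{(s)}$, and such that all the elements $\lambda(q',q)$ take prescribed
values.

We construct one pair at a time. Choose candidates successively, using a new
index $s$ for each. For each new candidate $q'$, require that
$\lambda(q',q)=0$ if $q$ belongs to a completed pair, and that
$\lambda(q',q)=e_q$ if $q$ is an earlier candidate for the present pair.
Among $2^{|\Gamma|}+1$ candidates, two have the same $a_q$. Keep these two and
discard the others. By Lemma~\ref{lem:reciprocity}, their block is
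\eqref{eq:block}, and their linking elements with the completed pairs vanish
in both directions. All the linking elements have augmentation zero, which
gives (b).
\end{proof}

\section{Patching and the linear system}\label{sec:patching}

We now pass from the group rings $R_m$ to a power series ring, where
greatest common divisors are available. We first introduce one auxiliary
prime that will not divide the final twist. Its variable is used to choose
the Frobenius elements of all the other primes.

\subsection{Limits}

Choose $\theta$ in the kernel of $G_\Q\to G_{\Q,\Sigma}$ whose image in
$(\Z/q)^\times$ is a generator for every prime $q\notin\Sigma$. This is
possible because the kernel maps onto $\prod_{q\notin\Sigma}\Z_q^\times$. Fix
a nonprincipal ultrafilter $\UU$ on the integers $\nu\ge3$.

Suppose that for each $\nu$ we are given distinct primes
$q_0,\dots,q_t\notin\Sigma$, all congruent to $1$ modulo $2^\nu$, with product
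$m_\nu$. We usually suppress the dependence of the primes on $\nu$. Sending
$1+X_j$ to the image of $\theta$ in $\Delta_{q_j}$ defines a surjection
\[
  \OO[[X_0,\dots,X_t]]\longrightarrow R_{m_\nu}.
\]
The power series ring is compact, and the kernels tend to zero. Hence every
sequence $r_\nu\in R_{m_\nu}$ has a well-defined limit $\lim r_\nu$ along
$\UU$, computed from arbitrary lifts. Limits commute with ring operations,
with setting variables equal to zero, and with evaluation at points whose
coordinates lie in $\{0,-2\}$. On $R_{m_\nu}$, evaluation at such a point is
the character $\chi_{m'}$, where $m'$ is the product of the $q_j$ with
$X_j=-2$.

\subsection{Separating the Euler factors}

For each $\nu$, fix a prime $q_0\notin\Sigma$ such that $\phi_{q_0}$ agrees
with $\iota$ on $\mu_{2^\nu}$ and on every $T_i/2^\nu$. Put
$\Lambda_0=\OO[[X_0]]$. For $g\in G_\Q$, write
\[
  \lim\Psi_{q_0}(g)=(1+X_0)^{\psi(g)},
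  \qquad
  Z_i(g)=\lim z_{i,q_0}(g)\in\Lambda_0^2.
\]
Then $\psi:G_\Q\to\Z_2$ is a homomorphism that vanishes on $G'$, and
$\psi(\theta)=1$. The map $Z_i$ is a cocycle for the action
$\rho_i(1+X_0)^\psi$. We do not need either map to be continuous. Since
$\det(1-\rho_i(\iota))=4$, the norm relation gives
\begin{equation}\label{eq:bottom}
  Z_i|_{X_0=0}=4z_{i,1}.
\end{equation}

\begin{proposition}[Target Frobenius elements]\label{prop:targets}
There are $\phi^{(1)},\phi^{(2)},\ldots\in G_\Q$ with the following
properties, where
\[
  \Phi_i^{(s)}=\rho_i(\phi^{(s)})(1+X_0)^{\psi(\phi^{(s)})},
  \qquad
  P_i^{(s)}=\det\bigl(\Phi_i^{(s)}-1\bigr)\in\Lambda_0.
\]
\begin{enumerate}[label=\textup{(\alph*)}]
\item The $\phi^{(s)}$ agree with $\iota$ on $F_\Sigma(\mu_{2^\infty})$ and
with each other on $\Q^{\mathrm{ab}}$. Moreover,
$\rho_i(\phi^{(s)})\equiv-1\pmod4$.
\item For each $i$, the series $P_i^{(s)}$ are nonzero and pairwise coprime.
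\item No prime factor of $P_i^{(s)}$ divides the vector
$\adj(\Phi_i^{(s)}-1)\,Z_i(\phi^{(s)})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H=G'\cap\bigcap_i\ker\rho_i$. This is a normal subgroup of $G_\Q$, and
$\iota$ is central modulo $H$. If $z=z_{i,1}$ vanished on $H$, then
$z(\iota g)=z(g\iota)$ would give $2z(g)=(1-g)z(\iota)$ for all $g$. This
contradicts $\exp^*(z)\ne0$. By \eqref{eq:bottom}, there is therefore
$\eta_i\in H$ with $Z_i(\eta_i)\ne0$. This vector of power series vanishes
only on a finite subset $\Omega_i$ of the open unit disc of $\overline\Q_2$.

Choose $\iota'\in\{\iota,\iota\theta\}$ with $\psi(\iota')\ne0$, and put
$S=(1+X_0)^{\psi(\iota')}$. We use elements of the form
\[
  \phi=\iota'\delta^{2h}\eta^2,\qquad h\ge1,\quad\eta\in H.
\]
They satisfy (a), because $\delta,\eta\in G'$ and $\Gal(F_\Sigma/F)$ has
exponent $2$. The matrix $\Phi_i$ and the series $P_i$ attached to $\phi$ do
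not depend on $\eta$:
\[
  \Phi_i=-\rho_i(\delta)^{2h}S,
  \qquad
  P_i=(1+\alpha_i^{2h}S)(1+\alpha_i^{-2h}S).
\]
We have $P_i\equiv(1+S)^2\not\equiv0\pmod\varpi$. By Weierstrass preparation,
$P_i$ has finitely many zeros in the open unit disc, and each prime factor of
$P_i$ vanishes at one of them. Since $\alpha_i$ is not a root of unity,
different values of $h$ give disjoint sets of zeros. Hence (b) holds if we use
a different $h$ for each $s$. Omitting finitely many $h$, we may assume for
every $i$ that no zero of $P_i$ lies in $\Omega_i$.

Fix such an $h$, and let $t$ be a zero of $P_i$. The matrix $\Phi_i(t)$ is not
scalar, so $\adj(\Phi_i(t)-1)\ne0$. The vectors
\[
  Z_i(g\eta_ig^{-1})(t)=(1+t)^{\psi(g)}\rho_i(g)\,Z_i(\eta_i)(t)
  \qquad(g\in G_\Q)
\]
span $\overline\Q_2^{\,2}$, by absolute irreducibility. Also
\[
  Z_i(\phi)=Z_i(\iota'\delta^{2h})+2\Phi_iZ_i(\eta).
\]
Thus $\adj(\Phi_i(t)-1)Z_i(\phi)(t)$, as a function of $\eta$, is a constant
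plus a nonzero homomorphism $H\to\overline\Q_2^{\,2}$. There are finitely many
pairs $(i,t)$. For each of them choose an element of $H$ on which the
homomorphism is nonzero, and let $\eta$ be a product of integer powers of
these elements. If the vector of exponents avoids finitely many proper affine
subspaces, then all our functions are nonzero at $\eta$. This proves (c).
\end{proof}

Now let $n\ge1$. For each $\nu$, choose a finite Galois extension $L_\nu/\Q$
that contains $F_\Sigma$ and $\mu_{2^\nu q_0}$, and such that all $\rho_i$ and
$z_{i,q_0}$ factor through $\Gal(L_\nu/\Q)$ modulo $2^\nu$. Apply
Proposition~\ref{prop:pairs} to $L_\nu$ and the elements $\phi^{(s)}$. We
obtain primes $q_1,\dots,q_{2n}$, congruent to $1$ modulo $2^\nu$ and
congruent to each other modulo $q_0$. The indices $s_j$ and the elements
\[
  \lambda_{jj'}=\lambda(q_j,q_{j'})\qquad(j,j'\ge1)
\]
range over finite sets, so they are constant on a set belonging to $\UU$. We
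restrict $\nu$ to this set. Put
\[
  m_\nu=q_0q_1\cdots q_{2n},\qquad \Lambda=\OO[[X_0,\dots,X_{2n}]],
\]
and let $\fm$ be the maximal ideal of $\Lambda$. For each form in the family,
define
\[
  \Phi_j=\lim\rho(\phi_{q_j})\Psi_{m_\nu}(\phi_{q_j})\in\mathrm{GL}_2(\Lambda),
  \qquad
  \FF=\lim\EE(z_{m_\nu})\in\Lambda.
\]

\subsection{The equations satisfied by the patched class}

Let $\GG_m$ be the Galois group over $\Q$ of the maximal pro-$2$ extension of
$F$ unramified outside $\Sigma$ and $m$. The group $G_F$ acts on
$T\otimes R_m$ through a pro-$2$ group, so $z_m$ factors through $\GG_m$. The
group $\GG_1$ is topologically finitely generated, because $F_\Sigma/F$ is
finite. Fix generators $g_1,\dots,g_b$.

We write $\bX$ and $\mathbf\Phi$ for the block diagonal matrices with
$2\times2$ blocks $X_j\cdot1$ and $\Phi_j$, for $0\le j\le2n$. Let
$\bar\rho:\F_2[\Gamma]\to M_2(\OO/\varpi)$ be the ring homomorphism induced by
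$\rho$.

\begin{proposition}[The linear system]\label{prop:system}
For each form there is $\bB_0\in M_{2b}(\OO)$, independent of $n$ and with
$\det\bB_0\ne0$, for which the following holds. There are $y\in\Lambda^{2b}$,
a vector $w=(w_0,\dots,w_{2n})$ with $w_j\in\Lambda^2$, and matrices
$\bA,\bB,\bC,\bL$ over $\Lambda$ such that
\begin{equation}\label{eq:system}
  \bM\begin{pmatrix}y\\w\end{pmatrix}=\FF e,
  \qquad
  \bM=\begin{pmatrix}\bB&\bC\bX\\-\bA&\mathbf\Phi-1-\bL\bX\end{pmatrix},
\end{equation}
where $e$ is the $2b$-th standard basis vector. Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\lim z_{m_\nu}(\phi_{q_j})=(\Phi_j-1)w_j$ for every $j$;
\item the constant term of $\bB$ is $\bB_0$;
\item for $j,j'\ge1$, the $(j,j')$ block of $\bL$ is congruent to
$\bar\rho(\lambda_{jj'})$ modulo $\fm$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $z=z_{m_\nu}$ and $\phi_j=\phi_{q_j}$.

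\emph{Local relations.} The inertia group of $\GG_{m_\nu}$ at the chosen place
above $q_j$ is a procyclic pro-$2$ group. Let $\tau_j$ be a generator that
acts on $T\otimes R_{m_\nu}$ by $1+X_j$. The relation
$\phi_j\tau_j=\tau_j^{q_j}\phi_j$ gives
\[
  z(\phi_j)+\phi_jz(\tau_j)
  =\frac{(1+X_j)^{q_j}-1}{X_j}\,z(\tau_j)+(1+X_j)^{q_j}z(\phi_j).
\]
Since $q_j\to1$ in $\Z_2$, we obtain
\[
  (\Phi_j-1)\lim z(\tau_j)=X_j\lim z(\phi_j).
\]
The constant term of $\Phi_j$ is congruent to $-1$ modulo $4$, so $X_j$ does
not divide $\det(\Phi_j-1)$. Hence there is $w_j\in\Lambda^2$ with
\begin{equation}\label{eq:local}
  \lim z(\tau_j)=X_jw_j,\qquad \lim z(\phi_j)=(\Phi_j-1)w_j.
\end{equation}
This is (a).

\emph{Generators.} For $j\ge1$, the cocycle $\kappa_{q_j}$ factors through
$\GG_{m_\nu}$. Its value at $g\tau_jg^{-1}$ is the image of $g$ in $\Gamma$,
and it vanishes on the conjugates of $\tau_{j'}$ for $j'\ne j$. We can
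therefore lift $g_1,\dots,g_b$ to elements $\tilde g_1,\dots,\tilde g_b$ of
$\GG_{m_\nu}$ at which all these cocycles vanish: multiply arbitrary lifts on
the left by suitable conjugates of the $\tau_j$.

The $\tilde g_h$ and $\tau_0,\dots,\tau_{2n}$ generate $\GG_{m_\nu}$. Indeed,
let $\Pi$ be the kernel of $\GG_{m_\nu}\to\Gamma$. The subgroup that they
generate maps onto $\GG_1$, and so contains an inertia group at every prime of
$F$ dividing $m_\nu$. Its intersection with $\Pi$ therefore maps onto the
Frattini quotient of the pro-$2$ group $\Pi$, and so equals $\Pi$. Put
\[
  y=\lim\bigl(z(\tilde g_1),\dots,z(\tilde g_b)\bigr).
\]

\emph{Fox derivatives.} By a word we mean an element of the free profinite
group on these generators. A continuous cocycle $c$ on this free group, with
values in $T\otimes R_{m_\nu}$, can be prescribed arbitrarily on the
generators and is determined by these values. Thus every word $\omega$ has
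matrices $A(\omega)$ and $L_j(\omega)$ over $R_{m_\nu}$ such that
\begin{equation}\label{eq:fox}
  c(\omega)=A(\omega)\bigl(c(\tilde g_h)\bigr)_h+\sum_jL_j(\omega)c(\tau_j)
\end{equation}
for every such $c$. The map $L_j$ is the matrix-valued cocycle with value $1$
at $\tau_j$ and value $0$ at the other generators. For $j\ge1$, the cocycle
$\bar\rho\circ\kappa_{q_j}$ has the same values on the generators. Hence
\[
  L_j(\omega)\equiv\bar\rho\bigl(\kappa_{q_j}(\omega)\bigr)\pmod{\fm}.
\]
Apply \eqref{eq:fox} to $z$ and to words representing
$\phi_0,\dots,\phi_{2n}$. Passing to the limit and using \eqref{eq:local}, we
obtain the lower rows of \eqref{eq:system}, together with (c).

\emph{Global relations.} For a word $\omega_0$ in $g_1,\dots,g_b$ alone, let
$A_0(\omega_0):V^b\to V$ be the analogous matrix at level $m=1$. Let
$\omega_0$ range over the words that represent $1$ or $\delta$ in $\GG_1$. The
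common kernel of these matrices is the space of normalized cocycles on $\GG_1$
with values in $V$. By Proposition~\ref{prop:kato}(c), it is the line spanned
by $z_1$. We may therefore select $2b-1$ linearly independent rows from these
matrices. Add the row $\sum_a\xi_aA_0(\omega_a)$, where $\omega_a$ represents
the element $h_a$ of \eqref{eq:functional}. Call the resulting square matrix
$\bB_0$. It is nonsingular because $\EE(z_1)\ne0$.

The kernel of $\GG_{m_\nu}\to\GG_1$ is normally generated by the $\tau_j$.
Hence each word $\omega_0$ used in $\bB_0$ can be obtained, by deleting the
letters $\tau_j$, from a word $\omega$ that represents the corresponding
element $1$, $\delta$ or $h_a$ in $\GG_{m_\nu}$. When all the variables are set
equal to zero, the $\tau_j$ act trivially and $A(\omega)$ becomes
$A_0(\omega_0)$. Now $z(1)=z(\delta)=0$ and $\lim\EE(z)=\FF$. Applying
\eqref{eq:fox} to these words and passing to the limit gives the upper rows of
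\eqref{eq:system}, together with (b).
\end{proof}

\section{Proof of the propagation theorem: congruences on a cube}\label{sec:proof}

The ring $\Lambda$ is a unique factorization domain. For each form, let $u$ be
a greatest common divisor of the entries of $y$ and $w$. We show that $\FF$ is
nonzero wherever $u$ and $\det\bM$ are nonzero. We then find one vertex of the
cube at which this happens for all the forms.

\begin{lemma}[The common factor]\label{lem:gcd}
The series $\FF$ divides $u\det\bM$ in $\Lambda$, and the constant term $u(0)$
divides $4\EE(z_1)$ in $\OO$.
\end{lemma}

\begin{proof}
Use a bar for the reduction $\Lambda\to\Lambda_0$ given by
$X_1=\dots=X_{2n}=0$. For $j\ge1$, put $P_j=P^{(s_j)}$, and let
$P=P_1\cdots P_{2n}$. By the choice of $L_\nu$, we have
$\overline\Phi_j=\Phi^{(s_j)}$ and
$\lim z_{q_0}(\phi_{q_j})=Z(\phi^{(s_j)})$. The Euler factor at $q_j$ in
$R_{q_0}$ has limit $P_j$. The norm relation and
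Proposition~\ref{prop:system}(a) therefore give
\begin{equation}\label{eq:reduction}
  \overline\FF=P\,\EE(Z),
  \qquad
  \bigl(\Phi^{(s_j)}-1\bigr)\overline w_j=P\,Z(\phi^{(s_j)}).
\end{equation}
By \eqref{eq:bottom}, the constant term of $\EE(Z)$ is $4\EE(z_1)\ne0$. In
particular $\overline\FF\ne0$, and $(y,w)\ne0$.

Write $(y,w)=uv'$. By \eqref{eq:system}, we have $\FF=u\FF'$ with
$\bM v'=\FF'e$. Thus
\[
  \det(\bM)\,v'=\FF'\adj(\bM)e.
\]
The entries of $v'$ have no common factor, so $\FF'$ divides $\det\bM$. This
proves the first assertion.

Multiply the second identity in \eqref{eq:reduction} by the adjugate matrix
and cancel $P_j$. We obtain
\[
  \overline w_j=\frac{P}{P_j}\,\adj\bigl(\Phi^{(s_j)}-1\bigr)Z(\phi^{(s_j)}).
\]
By Proposition~\ref{prop:targets}(b) and (c), no prime factor of $P_j$ divides
this vector. Since $\overline u$ divides $\overline w_j$, it is coprime to
$P_j$. But $\overline u$ also divides $\overline\FF=P\,\EE(Z)$. Hence it
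divides $\EE(Z)$, and the second assertion follows on setting $X_0=0$.
\end{proof}

For $x=(x_1,\dots,x_n)\in\{0,1\}^n$ and $G\in\Lambda$, let $G[x]\in\OO$ be the
value of $G$ at
\[
  X_0=0,\qquad X_{2a-1}=X_{2a}=-2x_a\quad(1\le a\le n).
\]
We say that a function on $\{0,1\}^n$ with values in an abelian group has
\emph{degree at most $d$} if it has the form
$\sum_{|I|\le d}c_I\prod_{a\in I}x_a$. For every $K\ge1$, the function $G[x]$
has degree less than $K$ modulo $\varpi^K$.

\begin{lemma}[The determinant]\label{lem:det}
For each form there is a function $\sigma:\{0,1\}^n\to\OO$ such that
$\sigma(0)=\det\bB_0$ and
\[
  \det\bM[x]\in4^{2n+1}\sigma(x)\,\OO^\times.
\]
For every $K\ge1$, it has degree at most $2b(K^2+2K)$ modulo $\varpi^K$.
\end{lemma}

\begin{proof}
The point attached to $x$ corresponds to the character $\chi_{m(x)}$, where
\[
  m(x)=\prod_{a=1}^n(q_{2a-1}q_{2a})^{x_a}.
\]
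This character is trivial at $\phi_{q_j}$ for $j\ge1$, by
Proposition~\ref{prop:pairs}(b). It is also trivial at $\phi_{q_0}$, because
$q_{2a-1}\equiv q_{2a}\pmod{q_0}$. Hence
\[
  \Phi_0[x]=-1,\qquad \Phi_j[x]=\rho(\phi^{(s_j)})\quad(j\ge1).
\]
As $X_0=0$, the only nonzero block of $\bM[x]$ in the columns of $w_0$ is the
diagonal block $-2$. It contributes a factor $4$ to the determinant. We delete
the rows and columns of $w_0$, keeping the same names for the remaining
matrices.

Let $\mathbf x=-\bX[x]/2$. The lower right block of $\bM[x]$ is $-2\bN(x)$,
where
\[
  \bN(x)=\diag_j\left(\frac{1-\rho(\phi^{(s_j)})}2\right)-\bL[x]\,\mathbf x.
\]
The first term is congruent to $1$ modulo $2$. By
Propositions~\ref{prop:system}(c) and~\ref{prop:pairs}(c), the matrix $\bN(x)$
is block diagonal modulo $\varpi$, with one block for each pair. The $a$-th
block is the identity if $x_a=0$, and is a fixed invertible matrix if $x_a=1$.
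Thus $\bN(x)$ is invertible over $\OO$. Moreover, there is a matrix $\bN'(x)$
over $\OO$, with entries of degree at most $1$, such that
$\bN'(x)\bN(x)\equiv1\pmod\varpi$ for all $x$. Therefore
\[
  \bN^{-1}\equiv\sum_{h=0}^{K-1}(1-\bN'\bN)^h\,\bN'\pmod{\varpi^K}.
\]
Modulo $\varpi^K$, the entries of $\bN$ have degree at most $K$. Hence those of
$\bN^{-1}$ have degree at most $(K-1)(K+1)+1=K^2$.

The Schur complement of the lower right block is the $2b\times2b$ matrix
\[
  \bS(x)=\bB[x]+\bC[x]\,\mathbf x\,\bN(x)^{-1}\bA[x].
\]
The factors $-2$ have cancelled, so its entries lie in $\OO$. They have degree
at most $K^2+2K$ modulo $\varpi^K$, and $\bS(0)=\bB_0$. We take
$\sigma=\det\bS$.
\end{proof}

The last ingredient is a standard recurrence property. It can also be deduced
from the Chevalley--Warning theorem, as in \cite{OpenAITwo}.

\begin{lemma}[Recurrence]\label{lem:recurrence}
Let $W$ be a finite abelian group and let $d\ge1$. If $n$ is large enough in
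terms of $|W|$ and $d$, then every function $\Theta:\{0,1\}^n\to W$ of degree
at most $d$ satisfies $\Theta(x)=\Theta(0)$ for some $x\ne0$.
\end{lemma}

\begin{proof}
Put $M=|W|\,d!$. By Ramsey's theorem, there is a set of $M$ coordinates such
that, for its subsets $I$ of size at most $d$, the coefficient $c_I$ depends
only on $|I|$. If $x$ is the indicator of this set, then
\[
  \Theta(x)-\Theta(0)=\sum_{h=1}^d\binom Mh c_h.
\]
Each $\binom Mh=\frac Mh\binom{M-1}{h-1}$ is divisible by $|W|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We restore the index $i$. Choose $K$ so that none of the $2r$ nonzero numbers
\[
  4\EE_i(z_{i,1}),\qquad\det\bB_{i,0}
\]
is divisible by $\varpi^K$. This choice does not depend on $n$. Next choose $n$
as in Lemma~\ref{lem:recurrence}, for $W=(\OO/\varpi^K)^{2r}$ and
$d=2b(K^2+2K)$. Carry out the construction of Section~\ref{sec:patching} with
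this $n$. The function
\[
  \Theta(x)=\bigl(u_i[x],\,\sigma_i(x)\bigr)_{1\le i\le r}\bmod\varpi^K
\]
has degree at most $d$. By Lemmas~\ref{lem:gcd} and~\ref{lem:det}, every
coordinate of $\Theta(0)$ is nonzero. Hence there is $x\ne0$ such that
$u_i[x]\ne0$ and $\det\bM_i[x]\ne0$ for every $i$. By Lemma~\ref{lem:gcd},
\[
  \FF_i[x]\ne0\qquad(i=1,\dots,r).
\]

The number $\FF_i[x]$ is the limit along $\UU$ of
$\EE_i\bigl(\chi_{m(x)}(z_{i,m_\nu})\bigr)$. These $r$ quantities are therefore
simultaneously nonzero for infinitely many $\nu$. For each such $\nu$,
Proposition~\ref{prop:kato}(b) gives
\[
  L(f_i\otimes\chi_{m(x)},k_i/2)\ne0\qquad(i=1,\dots,r).
\]
The integer $m(x)>1$ has at most $2n$ prime factors, all congruent to $1$
modulo $2^\nu$. Letting $\nu$ grow, we obtain infinitely many pairwise coprime
values of $m(x)$, prime to any given integer. Since the original forms were
twisted by $\chi_{D_0}$ at the start of Section~\ref{sec:kato}, this proves the
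theorem.
\end{proof}

\section{Application to multiquadratic towers}\label{sec:towers}

We return to the notation of the introduction. Each application of
Theorem~\ref{thm:main} doubles a finite group of non-vanishing twists.

\begin{theorem}\label{thm:tower}
Suppose that $D_0\in\NV$ has a prime factor not dividing $2N$. Then there is
an infinite real multiquadratic extension $K_\infty/\Q$ such that
\[
  L(f_i\otimes\chi_{D_0}\chi,k_i/2)\ne0
\]
for every $i$ and every continuous character $\chi$ of $\Gal(K_\infty/\Q)$.
\end{theorem}

\begin{proof}
Suppose that we have pairwise coprime squarefree integers $m_1,\dots,m_t>1$,
congruent to $1$ modulo $8$ and prime to $ND_0$, such that the conclusion holds
for the characters $\chi$ of $\Q(\sqrt{m_1},\dots,\sqrt{m_t})$. The case $t=0$
is the hypothesis. The $2^tr$ newforms $f_i\otimes\chi$ have levels dividing
$N(m_1\cdots m_t)^2$, and $D_0$ has an odd prime factor not dividing this
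number. Theorem~\ref{thm:main}, applied to this larger family, provides
$m_{t+1}$. Take $K_\infty=\Q(\sqrt{m_1},\sqrt{m_2},\dots)$.
\end{proof}

A newform with trivial character has a quadratic twist of root number $+1$. By
\cite[Theorem~B]{FH}, it then has infinitely many quadratic twists with nonzero
central value. One of the corresponding discriminants does not divide $8N$, so
Corollary~\ref{cor:tower} follows.

\begin{corollary}[Modular abelian varieties]
Let $A/\Q$ be isogenous to a product of quotients of $J_1(N)$. Suppose that
$L(A^{D_0},1)\ne0$ for a fundamental discriminant $D_0\nmid8N$. Then $A^D(\Q)$
is finite for infinitely many $D$, and $A^{D_0}$ has rank zero over every
number field in some infinite multiquadratic extension of $\Q$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:tower} to the newforms of weight $2$ occurring in
$L(A,s)$. By \cite[Corollary~14.3]{Kato}, the non-vanishing of $L(A^D,1)$
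implies that $A^D(\Q)$ is finite. The rank over a multiquadratic field is the
sum of the ranks of the corresponding quadratic twists.
\end{proof}

\section{The case of level one}\label{sec:example}

Consider the five normalized eigenforms of level one and weights $12$, $16$,
$20$ and $24$. Their Hecke eigenvalues at odd primes vanish modulo every prime
above $2$. Hence no Euler factor $1-a_qq^{-k/2}+q^{-1}$ at an odd prime $q$ is
a $2$-adic unit. We check that the hypothesis of Theorem~\ref{thm:main} holds
with $D_0=5$.

Let $\vartheta(z)=\sum_{n\in\Z}e^{2\pi in^2z}$. For $w=k/2-2$, let
$E_w(z)=1+ae^{2\pi iz}+\cdots$ be the Eisenstein series of weight $w$, and put
$G(z)=E_w(4z)$. Write a prime for $(2\pi i)^{-1}d/dz$. The Rankin--Cohen
bracket
\[
  \frac12\,G\vartheta'-\frac1{4w}\,\vartheta G'=\sum_{n\ge1}c(n)e^{2\pi inz}
\]
lies in Kohnen's plus space of weight $(k+1)/2$. Direct expansion gives
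$c(1)=1$ and $c(5)=a(w-2)/w$. The values are
\[
\begin{array}{cccc}
\toprule
k & w & a & c(5)\\
\midrule
12 & 4 & 240 & 120\\
16 & 6 & -504 & -336\\
20 & 8 & 480 & 360\\
24 & 10 & -264 & -1056/5\\
\bottomrule
\end{array}
\]
For $k=12,16,20$, the cuspidal plus space has dimension one. For $k=24$, it is
spanned by two Galois conjugate eigenforms. The last row shows that the fifth
coefficient is nonzero for one of them, and hence for both. By the
Kohnen--Zagier formula \cite[Theorem~1]{KZ}, the square of this coefficient is
a nonzero multiple of $L(f\otimes\chi_5,k/2)$. Thus $5\in\NV$, and $5$ is
regular.

Consequently the product of the five $L$-functions, which has degree $10$, has
infinitely many quadratic twists with nonzero central value. By
Theorem~\ref{thm:tower}, these twists contain a coset of an infinite group of
quadratic characters.

\begin{thebibliography}{99}

\bibitem{BFH}
D.~Bump, S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for
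$L$-functions of modular forms and their derivatives}, Invent. Math.
\textbf{102} (1990), 543--618.

\bibitem{BT}
A.~Burungale and Y.~Tian, \emph{A rank-zero $2$-converse to the Gross--Zagier
and Kolyvagin theorem}, arXiv:2611.11566.

\bibitem{CFH}
G.~Chinta, S.~Friedberg and J.~Hoffstein, \emph{Multiple Dirichlet series and
automorphic forms}, Proc. Sympos. Pure Math. \textbf{75} (2006), 3--41.

\bibitem{FH}
S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic
$L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. \textbf{142} (1995),
385--423.

\bibitem{FIMR}
J.~Friedlander, H.~Iwaniec, B.~Mazur and K.~Rubin, \emph{The spin of prime
ideals}, Invent. Math. \textbf{193} (2013), 697--749.

\bibitem{HK}
J.~Hoffstein and A.~Kontorovich, \emph{The first non-vanishing quadratic twist
of an automorphic $L$-series}, arXiv:1008.0839.

\bibitem{Kato}
K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular
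forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem{Koch}
H.~Koch, \emph{Galois theory of $p$-extensions}, Springer, 2002.

\bibitem{KZ}
W.~Kohnen and D.~Zagier, \emph{Values of $L$-series of modular forms at the
center of the critical strip}, Invent. Math. \textbf{64} (1981), 175--198.

\bibitem{KN}
D.~Kriz and A.~C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions},
arXiv:2310.20678.

\bibitem{Munshi}
R.~Munshi, \emph{A note on simultaneous nonvanishing twists}, J. Number Theory
\textbf{132} (2012), 666--674.

\bibitem{OpenAIGoldfeld}
OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for
elliptic curves}, preprint, 2026, github.com/openai/math.

\bibitem{OpenAITwo}
OpenAI, \emph{A pointwise $2$-converse for elliptic curves with rational
two-torsion}, preprint, 2026, github.com/openai/math.

\bibitem{Ribet}
K.~Ribet, \emph{Galois representations attached to eigenforms with
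Nebentypus}, Lecture Notes in Math. \textbf{601}, Springer, 1977, 17--51.

\bibitem{Rohrlich}
D.~Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers},
Invent. Math. \textbf{75} (1984), 409--423.

\bibitem{Scholze}
P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann.
Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), 811--863.

\bibitem{Smith}
A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree
$\ell$ twist families I}, arXiv:2207.05674.

\bibitem{Sweeting}
N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in
anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\bibitem{Waldspurger}
J.-L. Waldspurger, \emph{Sur les coefficients de Fourier des formes modulaires
de poids demi-entier}, J. Math. Pures Appl. \textbf{60} (1981), 375--484.

\bibitem{GoldfeldSim}
\emph{Goldfeld's conjecture implies simultaneous non-vanishing}, preprint,
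arXiv:2612.09182.

\bibitem{Eta}
\emph{Lacunarity of eta powers and simultaneous nonvanishing of quadratic
twists}, preprint, arXiv:2612.24994.

\end{thebibliography}

\end{document}
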